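\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\coeff}{\operatorname{coeff}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Degree growth of groups of birational maps]{On the degree growth of finitely generated groups of birational maps}
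\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, the degrees in a finitely generated group of birational maps are either polynomially bounded or grow exponentially with the word length. The same holds for monoids of dominant rational maps. For rationally connected varieties, the polynomial exponent and the least exponential rate are controlled by the dimension. As an application, we bound the heights of points along orbits. The main tool is a Margulis lemma for birational maps that almost preserve a big divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The growth of degrees is the basic measure of complexity in birational dynamics. For a birational map of a surface, the degrees of the iterates are bounded, or grow linearly, quadratically, or exponentially~\cite{DF01}. This classification, together with an action on a hyperbolic space, underlies the study of finitely generated subgroups of the plane Cremona group~\cite{Can11}.

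In higher dimensions, Hasselblatt and Propp asked whether the degrees of the iterates of a rational map can be subexponential and superpolynomial~\cite[Question 9.5]{HP07}. Urech attached a degree sequence to every finitely generated monoid of dominant rational maps, and studied the problem of which sequences occur~\cite{Ure18}. He showed that there are only countably many. Cantat and Xie showed that the unbounded degrees of a birational map cannot grow arbitrarily slowly~\cite{CX20}. Recently, Hu excluded intermediate growth for the iterates of a single map, using inequalities between mixed degrees~\cite{Hu26}. Hu and Song obtained bounds for the growth of heights under a single map~\cite{HS26}.

These bounds concern one cyclic monoid at a time, and the degrees in a group can grow faster than along any of its cyclic subgroups (Example~\ref{ex:exterior}). In this article, we settle the problem of intermediate growth for all finitely generated monoids in characteristic zero. Our proof is independent of~\cite{Hu26,HS26}. It rests on the minimal model program and on Birkar's boundedness theorems.

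\subsection{Degree sequences}
We work over an algebraically closed field $\Bbbk$ of characteristic zero. Let $X$ be a smooth projective variety of dimension $n$ with a very ample divisor $H$. Let $S$ be a finite set of dominant rational self-maps of $X$. A word $w$ in $S$, of length $|w|$, defines a map $f_w$. We set
\[
\deg(w)=f_w^*H\cdot H^{n-1},\qquad
D_S(j)=\max_{|w|\leq j}\deg(w),\qquad
\lambda(S)=\lim_{j\to\infty}D_S(j)^{1/j}.
\]
Degrees are submultiplicative up to a constant~\cite{Dan20}. Hence the limit exists, and $D_S(j)\geq c\lambda(S)^j$ for some $c>0$.

\begin{introthm}\label{thm:main}
Assume that $\lambda(S)=1$. Then the elements of $S$ are birational, and
\[
D_{S\cup S^{-1}}(j)=O(j^a)
\]
for some integer $a$. In particular, no finitely generated monoid of dominant rational self-maps of $X$ has intermediate degree growth.
\end{introthm}

We make no assumption on the group generated by $S$. For instance, it may contain free groups (Example~\ref{ex:free}). When $S$ has one element, the polynomial bound is due to Hu, whose exponent is much better than ours.

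\subsection{Rationally connected varieties}
For rationally connected varieties, and so for the Cremona groups, both sides of the dichotomy are uniform.

\begin{introthm}\label{thm:rc}
For every $n$ there are numbers $a(n)$ and $\epsilon(n)>0$ with the following property. If $X$ is rationally connected of dimension $n$, then exactly one of the following holds:
\begin{enumerate}
\item $\lambda(S)\geq 1+\epsilon(n)$, or
\item the elements of $S$ are birational and $D_{S\cup S^{-1}}(j)=O(j^{a(n)})$.
\end{enumerate}
\end{introthm}

The numbers $a(n)$ and $\epsilon(n)$ depend neither on the cardinality of $S$ nor on the degrees of its elements. For one birational map of a surface, the gap above $1$ is known, with a sharp value~\cite{BC16}.

\subsection{Heights}
Halburd proposed the polynomial growth of heights as a test for integrability~\cite{Hal05}. Our proof controls the coefficients of the maps $f_w$ as well as their degrees. This gives the following statement.

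\begin{introthm}\label{thm:heights}
Assume that $\Bbbk=\overline{\qq}$ and $\lambda(S)=1$. Let $h$ be a Weil height associated to $H$. There is an integer $a$ such that, for every $x\in X(\overline{\qq})$, we have
\[
h(f_w(x))\leq C_x|w|^a
\]
for some constant $C_x$ and all non-empty words $w$ in $S\cup S^{-1}$ with $f_w$ defined at $x$.
\end{introthm}

\subsection{A Margulis lemma}
The classical Margulis lemma describes the discrete groups generated by isometries that move a point very little. We prove an analogue in which the point is a big divisor.

Let $\KK/k$ be a function field. We call a set $\DD$ of divisorial valuations of $\KK/k$ \emph{complete} if it consists of the prime divisors of a $\qq$-factorial projective model and of finitely many other valuations. We write $\Cl(\DD)$ for the free abelian group on $\DD$ modulo principal divisors. We write $A\preceq B$ if $B-A$ is pseudo-effective on a common resolution.

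\begin{introthm}\label{thm:margulis}
For every $n$ there are numbers $\delta=\delta(n)>0$ and $N=N(n)$ with the following property. Let $X$ be a smooth projective $n$-fold whose canonical divisor is not pseudo-effective, and let $\KK=\Bbbk(X)$. Let $L$ be a big and semiample $\qq$-divisor on a birational model of $X$. Let $\Sigma$ be the set of birational self-maps $g$ of $X$ with
\[
(1+\delta)^{-1}L\preceq g^*L\preceq(1+\delta)L.
\]
Then the group generated by $\Sigma$ preserves:
\begin{enumerate}
\item a subfield $\Bbbk\subset k\subsetneq\KK$ such that $\KK/k$ is the function field of a geometrically rationally connected variety, and
\item a complete set $\DD$ of divisors of $\KK/k$ such that $\Cl(\DD)$ has rank at most $N$.
\end{enumerate}
\end{introthm}

A finite group has an exactly invariant polarization, and one studies it by the equivariant minimal model program and the boundedness of Fano varieties, following Prokhorov and Shramov~\cite{PS14}. Here no equivariant program is available. We run an ordinary one, and consider the fibration generated by the translates of the resulting Mori fiber space. Its generic fiber is close to being Calabi--Yau. We show that this bounds the number of divisors with small discrepancy, and a gap among these discrepancies yields $\DD$. Invariant sets of divisors were used for regularization problems in~\cite{CC19}.

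Section~\ref{sec:john} constructs $L$ when $\lambda(S)$ is close to $1$. Section~\ref{sec:cy} contains the boundedness statement, and Section~\ref{sec:fib} proves Theorem~\ref{thm:margulis}. In Section~\ref{sec:growth}, we lift polynomial bounds from $k$ to $\KK$, and we conclude by induction in Section~\ref{sec:proofs}.

\section{Preliminaries}

This section fixes the notation and states the results that we quote. The letter $k$ denotes a finitely generated extension of $\Bbbk$, or the algebraic closure of one. Varieties over $k$ are geometrically integral. Singularities and positivity are tested over $\bar k$. The minimal model program over $k$ is obtained by spreading out. Results stated in the literature over $\mathbb{C}$ are used through the Lefschetz principle.

\subsection{Divisors and valuations}
We identify a $\qq$-Cartier divisor on a projective model of $\KK/k$ with its pullbacks to higher models. Its \emph{trace} on another normal model is the push-forward from a common resolution. Automorphisms of $\KK$ that preserve $k$ act on these divisors and on divisorial valuations. We regard birational maps as automorphisms of $\KK$, and write $gL$ for $g^*L$. Recall that a divisorial valuation restricts on an intermediate field to the trivial valuation or to a multiple of a divisorial one.

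If $\DD\subset\DD'$ are complete sets, then
\begin{equation}\label{eq:cl}
0\to\zz^{\DD'\setminus\DD}\to\Cl(\DD')\to\Cl(\DD)\to0
\end{equation}
is exact, because a function without zeros or poles along $\DD$ lies in $k$.

For a big $\qq$-divisor $D$ on a smooth projective variety, $\sigma_E(D)$ is the infimum of $\coeff_E$ on $|D|_\qq$. For $D$ pseudo-effective, $\sigma_E(D)=\lim_{t\to0^+}\sigma_E(D+tH)$ with $H$ ample. This number is positive for only finitely many prime divisors of the variety~\cite[Chapter III]{Nak04}.

\subsection{Generalized pairs}
In our generalized pairs $(Y,\Gamma+M)$, see~\cite{BZ16}, the nef part $M$ is always big and semiample on a resolution. Suppose that the pair is $\epsilon$-lc with $\epsilon\leq\frac12$. Replacing $M$ by a general effective representative gives an ordinary $\epsilon$-lc pair, whose log discrepancies are no larger. We call it an \emph{associated pair}.

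The boundary of an associated pair is big. So by~\cite{BCHM10}, a minimal model program with scaling ends with a good minimal model or a Mori fiber space, and does not decrease log discrepancies. If we start from a log smooth pair with big adjoint divisor, then the contracted divisors are exactly those with $\sigma_E>0$.

\begin{lemma}\label{lem:model}
Let $\pi\colon W\to Z$ be a contraction onto a normal quasi-projective variety. Let $(W,\Omega+M)$ be log smooth, with $M$ semiample on $W$ and the coefficients of $\Omega$ in $[0,1-\epsilon]$. Assume that
\[
K_W+\Omega+M\sim_\qq\pi^*L+R,\qquad R\geq0,
\]
where $R$ has Iitaka dimension zero on the generic fiber, and every prime divisor of $Z$ is the image of a prime divisor not in the support of $R$. Then there is a birational contraction $W\dashrightarrow Y$ over $Z$ such that:
\begin{enumerate}
\item $Y$ is $\qq$-factorial and $(Y,\Omega_Y+M)$ is $\epsilon$-lc,
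\item $K_Y+\Omega_Y+M_Y$ is $\qq$-linearly equivalent to the pullback of $L$, so $-K_Y$ is big over $Z$, and
\item $(Y,\Omega_Y+M)$ and $(W,\Omega-R+M)$ have the same log discrepancies.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a good minimal model over $Z$. Only components of $R$ are contracted. The divisor $R_Y$ is semiample over $Z$ and has Iitaka dimension zero on the generic fiber, so it is vertical. Hence it is very exceptional and nef over $Z$. By the general negativity lemma~\cite[Lemma 3.3]{Bir12}, we have $R_Y=0$. This gives (1) and (2). On a common resolution, the two adjoint divisors in (3) are $\qq$-linearly equivalent and have the same push-forward to $Y$. So they are equal.
\end{proof}

Let $\pi\colon Y\to Z$ be a contraction of projective varieties, and let $(Y,\Gamma+M)$ be klt with $K_Y+\Gamma+M_Y\sim_\qq\pi^*L$. We say that a divisor $E$ over $Y$ \emph{lies above} a divisor $D$ over $Z$ if $\ord_E$ restricts to $m_E\ord_D$ for some $m_E>0$. With $a(E)$ the log discrepancy, we set
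\[
\ell(D)=\inf\{a(E)/m_E \mid E\text{ lies above }D\}.
\]
On each model $\nu\colon Z'\to Z$, the discriminant is $\Theta_{Z'}=\sum_D(1-\ell(D))D$.

\begin{theorem}[{\cite[Theorem 1.4]{Fil20}}]\label{thm:cbf}
On a sufficiently high smooth model $Z'$, the divisor $J=\nu^*L-K_{Z'}-\Theta_{Z'}$ is nef, and $\ell(D)$ is the log discrepancy of $(Z',\Theta_{Z'})$ for every $D$.
\end{theorem}

The discriminant is Galois invariant, so this applies over $k$.

\subsection{Fano type fibrations}
In this subsection the ground field is algebraically closed. A \emph{$(d,r,\epsilon)$-Fano type fibration} consists of a projective $\epsilon$-lc pair $(Y,\Delta)$ of dimension $d$, a contraction $\pi\colon Y\to Z$, and a very ample divisor $A$ on $Z$, such that:
\begin{itemize}
\item $K_Y+\Delta\sim_\qq\pi^*L$ and $-K_Y$ is big over $Z$, and
\item $A^{\dim Z}\leq r$ and $A-L$ is ample.
\end{itemize}
The morphism $\pi$ may be constant or birational.

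\begin{theorem}[{\cite[Theorems 1.2, 1.3 and 1.4]{Bir24}}]\label{thm:ftf}
Fix $d$, $r$ and $\epsilon$, and consider all $(d,r,\epsilon)$-Fano type fibrations.
\begin{enumerate}
\item The varieties $Y$ are bounded. The pairs $(Y,T)$, with $T$ reduced and $\frac12T\leq\Delta$, are log bounded.
\item There is a rational number $t=t(d,r,\epsilon)\in(0,1]$ such that $(Y,\Delta+tP)$ is klt for every $\qq$-Cartier divisor $P\geq0$ with $P\preceq\pi^*A+\Delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{thm:sing}
Fix $d$ and $\epsilon$. There is a rational number $\epsilon_1\in(0,\frac12]$ with the following property. Let $(Y,\Delta)$ be $\epsilon$-lc of dimension $d$, and let $\pi\colon Y\to Z$ be a contraction with $K_Y+\Delta\sim_{\qq,Z}0$ and $-K_Y$ big over $Z$. Then $(Y,\Delta+\epsilon_1\pi^*D)$ is lc over the generic point of each prime divisor $D\subset Z$.
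\end{theorem}

\begin{lemma}\label{lem:forms}
Let $F$ be a klt Fano variety, and let $D\equiv-cK_F$ be a $\qq$-Cartier Weil divisor. If there is a non-zero map $\mathcal{O}_F(D)\to\Omega_F^{[i]}$ with $i\geq1$, then $c<0$.
\end{lemma}

\begin{proof}
If $i=\dim F$, then $K_F-D$ is effective and $c\leq-1$. Let $i<\dim F$. The Bogomolov--Sommese theorem gives $\kappa(D)\leq i$~\cite[Theorem 7.2]{GKKP11}, so $c\leq0$. If $c=0$, then $D$ is torsion. Its index one cover is a klt Fano variety with a non-zero reflexive $i$-form. But this cover is rationally connected~\cite{Zha06}, so it has no such form~\cite[Theorem 5.1]{GKKP11}.
\end{proof}

\subsection{Integer matrices}
The \emph{growth rate} of a finite set of matrices is $\lim_j\max_{|w|\leq j}\|w\|^{1/j}$, where $w$ runs over words in the set. For block triangular matrices, it is the largest of the growth rates of the diagonal blocks. The next lemma is a form of Burnside's trace argument.

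\begin{lemma}\label{lem:matrices}
For every $N$ there is $\epsilon>0$ with the following property. If a finite set of integer $N\times N$ matrices has growth rate less than $1+\epsilon$, then $\|w\|=O(|w|^{N-1})$.
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the unital $\qq$-algebra that the matrices generate. It has a basis of words of length less than $N^2$. Its radical $\mathcal{J}$ is the kernel of the trace form. Put $m=(4N+1)^{N^2}$, and choose $\epsilon$ with $(1+\epsilon)^{m+N^2}\leq2$. The eigenvalues of a word $w$ have modulus at most $(1+\epsilon)^{|w|}$. So if $|w|\leq m$, then the class of $w$ in $\mathcal{A}/\mathcal{J}$ is determined by at most $N^2$ integer traces in $[-2N,2N]$. There are at most $m$ such classes.

Therefore, for some $l<m$, the words of length at most $l$ and at most $l+1$ have the same classes. Thus the whole monoid has finite image in $\mathcal{A}/\mathcal{J}$. It is bounded on each quotient of the filtration $\mathcal{J}^i\qq^N$, which has at most $N$ steps. The estimate follows.
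\end{proof}

\section{Almost invariant divisors}\label{sec:john}

In this section, we produce the divisor $L$ of Theorem~\ref{thm:margulis}. The construction imitates the extremal norm of Rota and Strang~\cite{RS60}, followed by John's choice of an inscribed ellipsoid of maximal volume.

\begin{proposition}\label{prop:john}
Given $n$ and $\delta>0$, there is $\epsilon>0$ with the following property. If $\dim X\leq n$ and $\lambda(S)<1+\epsilon$, then the elements of $S$ are birational, and there is a big and semiample $\qq$-divisor $L$ on a model of $X$ such that
\[
(1+\delta)^{-1}L\preceq sL\preceq(1+\delta)L\qquad\text{for all }s\in S.
\]
In particular, $\lambda(S\cup S^{-1})\leq1+\delta$.
\end{proposition}

\begin{proof}
We may take $\dim X=n$. By Siu's inequality~\cite[Theorem 2.2.15]{Laz04}, we have
\begin{equation}\label{eq:siu}
f_w^*H\preceq\frac{n\deg(w)}{H^n}\,H
\end{equation}
on a resolution of $f_w$. So each $s\in S$ has topological degree at most $\lambda(S)^n$, and is birational if $(1+\epsilon)^n<2$. If $n=1$, we take $L=H$. Assume $n\geq2$.

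Take $\epsilon$ rational and set $\rho=(1+\epsilon)^{-1}$. Let $\mathcal{C}$ be the set of finite rational convex combinations of the divisors $\rho^{|w|}wH$. Its elements are big and semiample, and $\rho s\mathcal{C}\subset\mathcal{C}$ for $s\in S$. By~\eqref{eq:siu}, the supremum $v$ of their volumes is finite. Choose $L\in\mathcal{C}$ with $L^n\geq\rho v$.

Let $L'=sL$, so that $L'^n=L^n$. Since $\frac12(L+\rho L')\in\mathcal{C}$, we get $(L+L')^n\leq2^n\rho^{-n-1}L^n$. Each product $L^i\cdot L'^{n-i}$ is at least $L^n$ by the Khovanskii--Teissier inequalities. Hence
\[
1\leq\frac{L^i\cdot L'^{n-i}}{L^n}\leq\xi:=1+2^n(\rho^{-n-1}-1).
\]
Put $x=L^{n-1}\cdot L'/L^n$, and let $t$ be the largest number with $tL'\preceq L$. Diskant's inequality~\cite[Theorem F]{BFJ09} reads
\[
\bigl(x^{1/(n-1)}-t\bigr)^n\leq x^{n/(n-1)}-1.
\]
So $t\geq1-(\xi^{n/(n-1)}-1)^{1/n}$, which exceeds $(1+\delta)^{-1}$ for small $\epsilon$. The same holds with $L$ and $L'$ exchanged.

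Finally, $wL\preceq(1+\delta)^{|w|}L$ for all words in $S\cup S^{-1}$. Each of $H$ and $L$ is dominated by a multiple of the other, and the last assertion follows.
\end{proof}

\section{Almost Calabi--Yau pairs}\label{sec:cy}

In this section, we bound the pairs whose adjoint divisor is small compared with the negativity of the cotangent bundle. Rationally connected $\epsilon$-lc Calabi--Yau pairs are bounded in codimension one~\cite{Bir23}. We adapt the induction on Fano type fibrations that is used there and in~\cite{BDCS24}.

For a non-zero rational $p$-form $\omega$ on a smooth variety $W$, let $\dv_W(\omega)$ be its divisor as a rational section of $\Omega^p_{W/k}$.

\begin{definition}
Let $(W,B+M)$ be a projective log smooth pair over $k$, with $M$ big and semiample on $W$. The pair is \emph{$\eta$-small} if $K_W+B+M$ is big, and
\[
K_W+B+M+\eta\dv_W(du_1\wedge\dots\wedge du_p)
\]
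is not pseudo-effective whenever $p\geq1$ and $u_1,\dots,u_p\in k(W)$ are algebraically independent over $k$.
\end{definition}

By convexity, an $\eta$-small pair is $\eta'$-small for every $\eta'\geq\eta$.

\begin{theorem}\label{thm:bounded}
Fix $d$ and a rational number $\epsilon\in(0,\frac12]$. There are positive numbers $\eta$, $r$ and $\epsilon'\leq\frac12$ with the following property. Let $(W,B+M)$ be an $\eta$-small pair of dimension $d$, where $B$ has coefficients in $[0,1-\epsilon]$. Then $W_{\bar k}$ is birational to a $\qq$-factorial, rationally connected, projective variety $Y$ that carries an $\epsilon'$-lc pair $(Y,\Gamma+M)$ and a very ample divisor $A$ such that:
\begin{enumerate}
\item for a prime divisor $E\subset Y$, we have $\coeff_E\Gamma\geq\coeff_EB$ if $E$ is a divisor on $W_{\bar k}$, and $\coeff_E\Gamma\geq1-\epsilon$ otherwise, and
\item $A^d\leq r$ and $A-(K_Y+\Gamma+M_Y)$ is ample.
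\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $d$, the case of a point being trivial. Let $\epsilon_1$ be given by Theorem~\ref{thm:sing}. Let $\eta_1$, $r_1$ and $\epsilon_1'$ be constants that work for $\epsilon_1$ in all dimensions less than $d$. Put
\[
\epsilon_2=\min\{\epsilon,\epsilon_1'\},\qquad t=t(d,r_1,\epsilon_2),\qquad\eta=\min\{\eta_1,t/2\}.
\]

\medskip
\noindent{\it Step 1:} We construct a fibration.

\medskip
Let $\tau$ be the least number such that $K_W+\tau(B+M)$ is pseudo-effective. The definition with $p=d$ gives
\begin{equation}\label{eq:tau}
1<1/\tau<1+\eta.
\end{equation}
Let $Y_0$ be a good minimal model of $(W,\tau B+\tau M)$. Its adjoint divisor is the pullback of an ample divisor $L$ by a contraction $Y_0\to Z$ with $\dim Z<d$. Intersecting with a general curve in a fiber shows that $\tau$ is rational. We write $a(E)$, $\ell(D)$ and $\Theta$ for the invariants of this fibration.

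For a divisor $E$ over $W$, set $\beta(E)=\tau\coeff_EB$ if $E$ lies on $W$, and $\beta(E)=1-\epsilon$ otherwise. Then
\[
e(E):=a(E)-1+\beta(E)
\]
is non-negative, and vanishes if $E$ lies on $Y_0$. On any log resolution $W_1$ of $(W,B)$ that dominates $Y_0$, write $\beta=\sum\beta(E)E$ and $R=\sum e(E)E$. Omitting pullbacks from the notation, we have
\begin{equation}\label{eq:R}
K_{W_1}+\beta+\tau M\sim_\qq L+R.
\end{equation}
The divisor $R$ is exceptional over $Y_0$. So it has Iitaka dimension zero on the generic fiber over $Z$.

\medskip
\noindent{\it Step 2:} We estimate $R$ above a divisor of the base.

\medskip
Suppose that $\pi\colon W_1\to Z_1$ is a morphism to a resolution of $Z$, and that $D\subset Z_1$ is a prime divisor. Let $c$ be the minimum of $e(E)/m_E$ over the prime divisors $E\subset W_1$ above $D$. We claim that
\begin{equation}\label{eq:c}
\ell(D)-1\leq c\leq\ell(D)-\epsilon_1.
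\end{equation}
The first inequality follows from $e(E)\geq a(E)-1$. For the second one, shrink $Z_1$ around the generic point of $D$. Then Lemma~\ref{lem:model} applies to $(W_1,\beta+\tau M)$ and $R-c\pi^*D$. The resulting pair is $\epsilon$-lc, and its log discrepancy is $a(E)-cm_E$ for every $E$ above $D$. Theorem~\ref{thm:sing}, applied to an associated pair, gives $\ell(D)-c\geq\epsilon_1$.

\medskip
\noindent{\it Step 3:} We construct an $\eta$-small pair on the base.

\medskip
If $Z$ is a point, this step is empty, and all divisors on the base in the later steps are zero. Otherwise, choose a log resolution $\widetilde Z$ of $(Z,\Theta_Z)$ as in Theorem~\ref{thm:cbf}. We also require that every prime divisor of $W$ that is vertical over $Z$ lies above a divisor of $\widetilde Z$. Choose a log resolution $\mu\colon\widetilde W\to W$ that dominates $Y_0$ and has a morphism $\pi\colon\widetilde W\to\widetilde Z$.

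Let $c(D)$ be the numbers of Step 2 for $\pi$. They vanish unless $D$ is exceptional over $Z$. For an ample divisor $A_0$ on $\widetilde Z$ and a small rational number $\kappa>0$, put
\[
C=\sum c(D)D,\qquad B_Z=\Theta_{\widetilde Z}+C,\qquad M_Z=J+\kappa A_0.
\]
By~\eqref{eq:c}, the pair $(\widetilde Z,B_Z)$ is log smooth with coefficients in $[0,1-\epsilon_1]$. The divisor $M_Z$ is ample, and $K_{\widetilde Z}+B_Z+M_Z\sim_\qq L+C+\kappa A_0$ is big.

Our choice of $\widetilde Z$ gives $\mu_*\pi^*C\leq\mu_*R$. Since $(1-\tau)(B+M)$ is big, it dominates $\kappa\mu_*\pi^*A_0$ for small $\kappa$. So~\eqref{eq:R} gives
\[
\mu_*\pi^*(K_{\widetilde Z}+B_Z+M_Z)\preceq K_W+B+M.
\]
For a rational form $\omega$ on $\widetilde Z$, we also have $\mu_*\pi^*\dv_{\widetilde Z}(\omega)\leq\dv_W(\omega)$. Hence $(\widetilde Z,B_Z+M_Z)$ is $\eta$-small.

From now on, we work over $\bar k$. By induction, we obtain an $\epsilon_1'$-lc pair $(Z',\Gamma_Z+M_Z)$ and a very ample divisor $A'$ on $Z'$. Write $L'$ for the adjoint divisor of this pair and $a'(D)$ for its log discrepancies.

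\medskip
\noindent{\it Step 4:} We lift the bounded model of the base.

\medskip
On a common resolution $Z''$ of $\widetilde Z$ and $Z'$, put $G=\sum(\ell(D)-a'(D))D$. By Theorem~\ref{thm:cbf}, we have $\ord_DG=\ell(D)-a'(D)$ for every divisor $D$ over $Z$, and
\[
L'\sim_\qq L+G+\kappa A_0.
\]
We claim that above each prime divisor $D\subset Z'$ there is a divisor $E_D$ with
\begin{equation}\label{eq:ED}
e(E_D)\leq m_{E_D}\ord_DG.
\end{equation}
If $D$ lies on $\widetilde Z$, then condition (1) for $Z'$ gives $\ord_DG\geq c(D)$, and we find $E_D$ on $\widetilde W$. There are finitely many other $D$. For these, condition (1) gives $\ord_DG\geq\ell(D)-\epsilon_1$, and we use~\eqref{eq:c}.

Choose a log resolution $W'\to\widetilde W$ that contains all the $E_D$ and has a morphism $\pi\colon W'\to Z''$. We may assume that $\beta$, $R$ and $\pi^*G$ together have simple normal crossing support. Put
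\[
\Delta^\sharp=\beta-R+\pi^*G.
\]
A horizontal divisor has coefficient at most $1-\epsilon$ in $\Delta^\sharp$. A divisor $E$ above some $D$ has coefficient
\[
1-a(E)+m_E(\ell(D)-a'(D))\leq1-m_Ea'(D)\leq1-\epsilon_1'.
\]
Let $\Lambda\sim_\qq\kappa\pi^*A_0$ be general, with small coefficients. Taking the maximum coefficient by coefficient, set
\[
\Omega=\max\{\beta,\Delta^\sharp\}+\Lambda,\qquad
R^\sharp=\max\{\beta,\Delta^\sharp\}-\Delta^\sharp.
\]
Then $K_{W'}+\Omega+\tau M\sim_\qq L'+R^\sharp$. The divisors $R^\sharp$ and $R$ have the same horizontal part. By~\eqref{eq:ED}, no $E_D$ is a component of $R^\sharp$. So Lemma~\ref{lem:model} yields a contraction $q\colon Y\to Z'$ and an $\epsilon_2$-lc pair $(Y,\Omega_Y+\tau M)$ with adjoint divisor $q^*L'$. An associated pair $(Y,\Delta)\to Z'$ is a $(d,r_1,\epsilon_2)$-Fano type fibration. The variety $Y$ is rationally connected by~\cite{Zha06,GHS03}.

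\medskip
\noindent{\it Step 5:} We rescale the boundary and choose the polarization.

\medskip
By Theorem~\ref{thm:ftf}(2), the pair $(Y,(1+t)\Delta)$ is klt. By~\eqref{eq:tau} and the linearity of log discrepancies, $(Y,\Delta/\tau)$ is $\frac{\epsilon_2}{2}$-lc. We set $\Gamma=\Omega_Y/\tau$ and $\epsilon'=\epsilon_2/2$. Then $(Y,\Gamma+M)$ is $\epsilon'$-lc, and (1) holds because $\Omega\geq\beta$.

Let $T\in|q^*A'|$ be general. Apply Theorem~\ref{thm:ftf}(1) to $(Y,\Delta+\frac12T)$ and $2A'$. We obtain a very ample divisor $A_1$ on $Y$ with $A_1^d$ and $A_1^{d-1}\cdot T$ bounded. Since $T$ is nef, the Khovanskii--Teissier inequalities bound all the products $A_1^{d-i}\cdot T^i$. So the very ample divisor $A=(2d+1)A_1+2T$ has bounded volume. Finally, $A-(K_Y+\Gamma+M_Y)$ is $\qq$-linearly equivalent to
\[
(2d+1)A_1+\Bigl(\frac1\tau-1\Bigr)K_Y+\Bigl(2-\frac1\tau\Bigr)T+\frac1\tau q^*(A'-L').
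\]
This is ample, because $1<1/\tau<2$ and $K_Y+2dA_1$ is nef by the cone theorem.
\end{proof}

We now take $B=0$. The system $|K_{W'}+M|_\qq$ is the same on all smooth models $W'\to W$. We denote it by $|K+M|_\qq$. Thus each member has a coefficient along every divisorial valuation $E$ of $k(W)/k$. Let $\sigma(E)$ be the infimum of these coefficients, and put
\[
\DD_c=\{E\mid\sigma(E)\leq c\}.
\]

\begin{proposition}\label{prop:count}
For every $d$ there are positive numbers $\eta$, $c_0$, $C$ and a positive integer $N$ such that every $\eta$-small pair $(W,M)$ of dimension $d$ satisfies:
\begin{enumerate}
\item $\DD_c$ is complete for $0\leq c\leq c_0$, and $\Cl(\DD_c)$ has rank at most $N$,
\item $\DD_{c_0}\setminus\DD_0$ has fewer than $N$ elements, and
\item $\coeff_ED\leq C$ for all $E\in\DD_{c_0}$ and all $D\in|K+M|_\qq$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:bounded} with $\epsilon=\frac12$, taking $r$ to be an integer. Let $a(E)$ denote the log discrepancies of $(Y,\Gamma+M)$, and let $(Y,\Delta)$ be an associated pair. The identity of $Y$ is a $(d,r,\epsilon')$-Fano type fibration. Put $t=t(d,r,\epsilon')$ and $c_0=t/(4r)$. We do not distinguish a divisor from its components over $\bar k$.

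Let $D\in|K+M|_\qq$, with trace $D_Y$. The effective divisor $D_Y+\Gamma$ is $\qq$-linearly equivalent to $K_Y+\Gamma+M_Y$. The negativity lemma gives
\[
\coeff_ED=a(E)-1+\ord_E(D_Y+\Gamma).
\]
Hence $a(E)\leq1+\sigma(E)$. By Theorem~\ref{thm:ftf}(2), we have $\ord_E(D_Y+\Gamma)\leq a(E)/t$. This proves (3) with $C=1+2/t$.

There is $P\in|rA|$ that contains the singular locus of $Y$. Indeed, project $Y$ finitely and birationally onto a hypersurface, and use a partial derivative of its equation. By Theorem~\ref{thm:ftf}(2), the boundary
\[
\Delta'=\Delta+\frac t2\Bigl(\Delta+\frac Pr\Bigr)
\]
is $\frac{\epsilon'}2$-lc. The divisor $(d+3)A-(K_Y+\Delta')$ is ample, because $K_Y+2dA$ is nef.

Let $E\in\DD_{c_0}$ be exceptional over $Y$. If its center lies in the singular locus, then $\ord_EP\geq1$. Otherwise its log discrepancy for $(Y,0)$ is at least $2$, so $\ord_E\Delta\geq\frac12$. In both cases, its log discrepancy for $(Y,\Delta')$ is at most $1$. By~\cite[Corollary 1.4.3]{BCHM10}, any finite set of such divisors is extracted by a birational morphism $Y'\to Y$ with effective crepant boundary.

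By Theorem~\ref{thm:ftf}(1), these varieties $Y'$ are bounded. They are rationally connected, so the rank of $\Cl(Y')$ is at most some $N=N(d)$. Hence there are finitely many such divisors, and we may extract them all. Over $\bar k$, the group $\Cl(\DD_c)$ is then a quotient of $\Cl(Y')$. Extension of scalars has torsion kernel on class groups, so the rank over $k$ is also at most $N$. The set $\DD_0$ consists of the prime divisors of a minimal model of $(W,M)$. This proves (1), and (2) follows from~\eqref{eq:cl}.
\end{proof}

\section{Invariant fibrations}\label{sec:fib}

In this section, we prove the Margulis lemma, and then treat the varieties to which it does not apply.

\begin{proof}[Proof of Theorem~\ref{thm:margulis}]
Take constants $\eta$, $c_0$, $C$, $N$ for Proposition~\ref{prop:count} and Theorem~\ref{thm:bounded} in all dimensions $d\leq n$. By~\cite[Theorem 1.1]{Bir21}, the $\frac12$-lc Fano varieties $F$ of dimension at most $n$ are bounded. So each has a very ample divisor $A_F$ with $-K_F\cdot A_F^{\dim F-1}\leq c_1$, for a constant $c_1=c_1(n)$. Choose positive rational numbers $\gamma<\frac14$ and then $\delta<\gamma/2$ such that
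\begin{equation}\label{eq:constants}
\Bigl(\frac{(1+\delta)^n}{1-2\gamma}-1\Bigr)c_1<\eta
\qquad\text{and}\qquad
\frac{6C\delta}{\gamma}\leq\frac{c_0}{N}.
\end{equation}
Observe that $\Sigma$ is symmetric and contains the identity.

\medskip
\noindent{\it Step 1:} We define the invariant subfield.

\medskip
We may assume that $L$ is a divisor on $X$. Since $K_X$ is not pseudo-effective, there is a rational multiple $M$ of $L$ such that $K_X+(1-\gamma)M$ is big and $K_X+(1-2\gamma)M$ is not pseudo-effective. A minimal model program for the latter divisor ends with a Mori fiber space $Y\to Z$, where $Y$ is $\frac12$-lc.

Put $k_0=\Bbbk(Z)$ and $k_{i+1}=\bigcap_{g\in\Sigma}gk_i$. This is a decreasing chain of subfields that are algebraically closed in $\KK$. Each strict inclusion lowers the transcendence degree. So $k:=k_n$ is invariant under $\Sigma$, and $k\neq\KK$. Let $W$ be a smooth projective model of $\KK/k$ on which $M$ is a divisor.

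\medskip
\noindent{\it Step 2:} We show that $(W,M)$ is $\eta$-small.

\medskip
The divisor $K_W+M$ is big. Let $\omega=du_1\wedge\dots\wedge du_p$, where the $u_i$ are algebraically independent over $k$. Since $u_1\notin k$, there is a product $g$ of $n$ elements of $\Sigma$ such that $u_1\notin k':=gk_0$. Transport $Y\to Z$ by $g$, and let $F$ be its generic fiber. It is a $\qq$-factorial $\frac12$-lc Fano variety over $k'$, of Picard number one, with function field $\KK$.

Let $\deg_F$ be the degree with respect to $A_F$, computed over $\overline{k'}$. It is an integer on Weil divisors. For a divisor on $W$, it means the degree of the trace on $F$, which is non-negative for pseudo-effective divisors. We have
\[
\deg_FK_F+(1-2\gamma)\deg_F(gM)<0
\qquad\text{and}\qquad M\preceq(1+\delta)^ngM.
\]
Since $W$ is smooth, $\deg_FK_W\leq\deg_FK_F$. So~\eqref{eq:constants} gives
\begin{equation}\label{eq:degsmall}
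\deg_F(K_W+M)<\eta.
\end{equation}

On the smooth locus $F^\circ$, there is an exact sequence
\[
0\to\Omega_{k'/k}\otimes\mathcal{O}_{F^\circ}\to\Omega_{F^\circ/k}\to\Omega_{F^\circ/k'}\to0.
\]
It filters $\Omega^p_{F^\circ/k}$ with quotients $\Omega^{p-i}_{k'/k}\otimes\Omega^i_{F^\circ/k'}$. As $u_1$ is transcendental over $k'$, the decomposable form $\omega$ does not lie in the piece with $i=0$. Let $D$ be the divisor of $\omega$ as a section of $\Omega^p_{F^\circ/k}$. We get a non-zero map $\mathcal{O}_F(D)\to\Omega^{[i]}_{F/k'}$ for some $i\geq1$. By Lemma~\ref{lem:forms}, we have $\deg_FD\leq-1$.

The trace of $\dv_W(\omega)$ on $F$ is at most $D$. With~\eqref{eq:degsmall}, this shows that $K_W+M+\eta\dv_W(\omega)$ has negative degree. So $(W,M)$ is $\eta$-small. In particular, $W_{\bar k}$ is rationally connected by Theorem~\ref{thm:bounded}.

\medskip
\noindent{\it Step 3:} We find the invariant set of divisors.

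\medskip
By Proposition~\ref{prop:count}(2), there is $c\geq0$ with $c+c_0/N\leq c_0$ such that $\sigma$ takes no value in $(c,c+c_0/N]$. We show that $\DD:=\DD_c$ is invariant.

Let $E\in\DD_c$ and $g\in\Sigma$. The two classes below are big, so we may choose effective divisors
\[
G\sim_\qq gM-(1-2\delta)M,\qquad G'\sim_\qq(1+2\delta)M-gM.
\]
Choose $D_0\in|K+(1-\gamma)M|_\qq$. Then $D_0+\frac{\gamma}{4\delta}(G+G')$ belongs to $|K+M|_\qq$. By Proposition~\ref{prop:count}(3),
\[
\coeff_ED_0\leq C\qquad\text{and}\qquad\coeff_EG\leq4C\delta/\gamma.
\]
For every $D\in|K+M|_\qq$, we have
\[
\Bigl(1-\frac{2\delta}{\gamma}\Bigr)D+\frac{2\delta}{\gamma}D_0+G\in|K+gM|_\qq.
\]
Since $g$ preserves $k$, it carries $|K+M|_\qq$ onto $|K+gM|_\qq$. Therefore
\[
\sigma(g^{-1}E)\leq\sigma(E)+6C\delta/\gamma\leq c+c_0/N,
\]
and $g^{-1}E\in\DD_c$. The set $\Sigma$ is symmetric, so $\DD$ is invariant. It has the required properties by Proposition~\ref{prop:count}(1).
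\end{proof}

The remaining case is the existence of quasi-minimal models~\cite[\S4]{PS14}. We recall an argument.

\begin{lemma}\label{lem:psef}
If $K_X$ is pseudo-effective, then ${\rm Bir}(X)$ preserves a complete set of divisors of $\Bbbk(X)/\Bbbk$.
\end{lemma}

\begin{proof}
The number $\sigma_E(K_{X'})$ is the same on all smooth projective models $X'$ that contain $E$. It is positive if $E$ is exceptional over $X$. So the set of divisors where it vanishes is invariant. For small $t>0$, this set consists of the prime divisors of $X$ with $\sigma_E(K_X+tH)=0$. These are the prime divisors of a minimal model of $(X,tH)$.
\end{proof}

\section{Growth in fibrations}\label{sec:growth}

In this section, we pass from polynomial bounds on a subfield to polynomial bounds on the whole field. We measure degrees and coefficients at the same time.

\begin{definition}
The \emph{size} of a polynomial with integer coefficients is the maximum of its degree and the logarithm of the sum of the absolute values of its coefficients. A family $(u_\iota)$ in a field \emph{has size $O(m_\iota)$} if, for a single finite tuple $z$ in that field, we can write $u_\iota=P_\iota(z)/Q_\iota(z)$ with $P_\iota$ and $Q_\iota$ of size $O(m_\iota)$. A finite set $S$ of automorphisms \emph{has exponent $a$} on the field if, for each element $u$, the family $(wu)_w$ has size $O(|w|^a)$.
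\end{definition}

It suffices to check the last condition on generators of the field. If $S$ has exponent $a$ and $(u_\iota)$ has size $O(m_\iota)$, then substitution shows that $(wu_\iota)$ has size $O(|w|^am_\iota)$.

\begin{lemma}\label{lem:cramer}
Let $\KK/k$ be finitely generated, of transcendence degree $d$. Fix an integer $l$ and a finite tuple $z$ in $\KK$.
\begin{enumerate}
\item If $l$ subspaces of $\KK$ are each spanned over $k$ by monomials in $z$ of degree $O(m)$, then their intersection has a basis of size $O(m^{d+1})$.
\item Let $v,e_1,\dots,e_l$ have size $O(m)$. If the $e_i$ are linearly independent over $k$ and $v=\sum c_ie_i$ with $c_i\in k$, then the $c_i$ have size $O(m)$ in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\KK=k(x_1,\dots,x_d,y)$, with $y$ integral over $k[x]$, of degree $e$. Choose a finite tuple $t$ in $k$ such that the minimal polynomial of $y$ has coefficients in $\zz[t,x]$, and the given tuple lies in $\qq(t,x,y)$. Clear denominators and reduce modulo the minimal polynomial. The given elements become integer polynomials in $t,x,y$ of size $O(m)$.

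Express them in the $k$-basis $x^Iy^i$, $i<e$, of $k[x,y]$. Only $O(m^d)$ coordinates occur, and each is an integer polynomial in $t$ of size $O(m)$. In (2), the $c_i$ are quotients of $l\times l$ minors. In (1), select a basis of each subspace among the given monomials. The intersection is then described by a linear system with $O(m^d)$ equations and unknowns. Its solution space has a basis whose entries are minors, and these have size $O(m^{d+1})$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $S$ be a finite set of automorphisms of $\KK$ that preserve a subfield $k$ and a complete set $\DD$ of divisors of $\KK/k$. Let $W$ be a smooth projective model of dimension $d$ that contains all the divisors in $\DD$, and let $H$ be a very ample divisor on $W$ supported in $\DD$. Assume that:
\begin{enumerate}
\item $S$ has exponent $a$ on $k$, and
\item the class of $H$ lies in a finitely generated $S$-stable subgroup $\Lambda\subset\Cl(\DD)$, and words act on $\Lambda_\rr$ with norm $O(|w|^b)$, where $b\geq1$.
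\end{enumerate}
Then $S$ has exponent $a+1+b(d+1)$ on $\KK$.
\end{proposition}

\begin{proof}
Put $m=(|w|+1)^b$. For each word $w$, choose a divisor $D_w$ of class $w[H]$, supported in a fixed finite subset of $\DD$, with coefficients $O(m)$. For the empty word, take $D_\emptyset=H$. Set
\[
U_w=\{u\in\KK\mid\ord_Eu+\coeff_ED_w\geq0\text{ for all }E\in\DD\}.
\]
For $s\in S$, the divisor $sD_w-D_{sw}$ is principal, has coefficients $O(m)$, and is supported in a fixed finite set. The principal divisors with this support form a lattice. So $sD_w-D_{sw}=\dv(g_{s,w})$, where $g_{s,w}$ is a monomial in finitely many fixed functions, with exponents $O(m)$. We have
\[
g_{s,w}\,s(U_w)=U_{sw}.
\]
In particular, all the spaces $U_w$ have the same finite dimension $l$ over $k$.

\medskip
\noindent\textit{Claim:} The space $U_w$ has a basis $e_w$ of size $O(m^{d+1})$.

\begin{proof}[Proof of the Claim]
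Let $V$ be a $\qq$-factorial projective model whose prime divisors lie in $\DD$. Let $F$ be the sum of the finitely many prime divisors of $W$ outside $\DD$. Pulling back from $V$, we see that the elements of $U_w$ have poles of order $O(m)$ along $F$. Hence $U_w=H^0(W,D)$, where $D=\sum c_iB_i$ for fixed prime divisors $B_i$, and $m':=\sum|c_i|=O(m)$.

Fix a very ample divisor $A$ such that all the divisors $A\pm B_i$ are base point free. Their multi-section ring is finitely generated. The divisor $D+m'A$ is a sum of $m'$ of them. So $H^0(W,D+m'A)$ is spanned by monomials of degree at most $m'$ in finitely many fixed functions. If $h$ runs over a basis of $H^0(W,A)$, then
\[
H^0(W,D)=\bigcap_h h^{-m'}H^0(W,D+m'A),
\]
because $A$ is base point free. We conclude by Lemma~\ref{lem:cramer}(1).
\end{proof}

Regard $e_w$ as a column vector, and write $g_{s,w}\,s(e_w)=M_{s,w}\,e_{sw}$ with $M_{s,w}\in{\rm GL}_l(k)$. By Lemma~\ref{lem:cramer}(2), the entries of $M_{s,w}$ have size $O(m^{d+1})$ in $k$. By induction on the length, $w(e_\emptyset)$ is a $\KK^*$-multiple of $P_we_w$, where
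\[
P_\emptyset=1\qquad\text{and}\qquad P_{sw}=s(P_w)M_{s,w}.
\]
If $|w|=j$, then $P_w$ is a product of $j$ matrices of the form $w''(M_{s,w'})$, with $|w'|,|w''|\leq j$. Each has size $O(j^{a+b(d+1)})$. After clearing denominators, we see that $P_w$ has size $O(j^{a+1+b(d+1)})$. The same bound follows for $w(u/u')$, where $u$ and $u'$ are entries of $e_\emptyset$. These quotients generate $\KK$ over $k$, because $U_\emptyset$ contains $H^0(W,H)$.
\end{proof}

The next lemma provides the subgroup $\Lambda$.

\begin{lemma}\label{lem:lattice}
Let $S$ be a finite set of birational self-maps of $X$ that preserve a subfield $k=\Bbbk(Z)$ of $\KK=\Bbbk(X)$ and a complete set $\DD$ of divisors of $\KK/k$.
\begin{enumerate}
\item The induced set $S_Z$ of self-maps of $Z$ satisfies $\lambda(S_Z)\leq\lambda(S)$.
\item Every class in $\Cl(\DD)$ lies in a finitely generated $S$-stable subgroup $\Lambda$ such that $S$ has growth rate at most $\lambda(S)$ on $\Lambda_\rr$.
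\end{enumerate}
\end{lemma}

\begin{proof}
A change of model or of polarization changes the degrees by a bounded factor~\cite{Dan20}. So we may assume that $X\to Z$ is a morphism, that $X$ contains all the divisors in $\DD$, and that $H-H_Z$ is ample, where $H_Z$ is the pullback of a polarization of $Z$. For $e=\dim Z>0$, we have
\[
wH_Z\cdot H_Z^{e-1}\cdot H^{n-e}\leq wH\cdot H^{n-1}.
\]
The left side is a fixed positive multiple of the degree of $w$ on $Z$. This proves (1).

The restriction $\Pic(X)\to\Cl(\DD)$ is surjective. Since $\DD$ is invariant, it carries $f_w^*$ to the action of $w$. Let $P$ be the image of $\Pic^0(X)$. Then $\Cl(\DD)/P$ is finitely generated. The operator $f_w^*$ sends a fixed basis of ample classes to pseudo-effective classes of degree $O(\deg w)$. So $w$ acts on $(\Cl(\DD)/P)_\rr$ with norm $O(\deg w)$.

The ring $\mathcal{E}={\rm End}(\Pic^0(X))$ is finitely generated as a group. For a holomorphic $1$-form $\omega$, the form $i\omega\wedge\bar\omega$ is bounded by a multiple of a K\"ahler form in the class $H$. Thus $\|f_w^*\omega\|_{L^2}^2=O(\deg w)$. It follows that $f_w^*$ has norm $O(\deg(w)^{1/2})$ in $\mathcal{E}_\rr$.

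Choose classes $H_1,\dots,H_r$ that include the given one and generate $\Cl(\DD)$ modulo $P$. Write $sH_i=\sum_j c_{sij}H_j+p_{si}$ with $p_{si}\in P$. Let $\Lambda$ be generated by the $H_i$ and by the image of the $\mathcal{E}$-module spanned by lifts of the $p_{si}$. It is finitely generated and $S$-stable. The group $\Lambda\cap P$ lies in the image of a finitely generated $\mathcal{E}$-module. So both $(\Lambda\cap P)_\rr$ and $(\Lambda/\Lambda\cap P)_\rr$ have growth rate at most $\lambda(S)$. This proves (2).
\end{proof}

\section{Degrees and heights}\label{sec:proofs}

In this section, we deduce the first three theorems of the introduction from the following stronger statement.

\begin{theorem}\label{thm:size}
Let $S$ be a finite set of dominant rational self-maps of a smooth projective $n$-fold $X$.
\begin{enumerate}
\item If $\lambda(S)=1$, then the elements of $S$ are birational, and $S\cup S^{-1}$ has a finite exponent on $\Bbbk(X)$.
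\item There are numbers $a(n)$ and $\epsilon(n)>0$ such that, if $X$ is rationally connected and $\lambda(S)<1+\epsilon(n)$, then the elements of $S$ are birational, and $S\cup S^{-1}$ has exponent $a(n)$ on $\Bbbk(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (1). By Proposition~\ref{prop:john}, applied for every $\delta$, the elements of $S$ are birational and $\lambda(S\cup S^{-1})=1$. So we may assume that $S$ is symmetric. We use induction on $n$, starting from the exponent $0$ on $\Bbbk$.

For $n>0$, the set $S$ preserves a subfield $k\subsetneq\KK=\Bbbk(X)$, algebraically closed in $\KK$, and a complete set $\DD$ of divisors of $\KK/k$. If $K_X$ is pseudo-effective, this is Lemma~\ref{lem:psef}. Otherwise, it follows from Proposition~\ref{prop:john} and Theorem~\ref{thm:margulis}. By Lemma~\ref{lem:lattice}(1) and induction, $S$ has a finite exponent on $k$. By Lemma~\ref{lem:lattice}(2) and Lemma~\ref{lem:matrices}, the second hypothesis of Proposition~\ref{prop:lift} holds. So $S$ has a finite exponent on $\KK$.

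For (2), let $N$ bound the ranks in Theorem~\ref{thm:margulis} in all dimensions up to $n$. Choose $\epsilon_0>0$ that works in Lemma~\ref{lem:matrices} for all ranks up to $N$, and in Proposition~\ref{prop:john} for each of $\delta(1),\dots,\delta(n)$. By Proposition~\ref{prop:john}, we can choose $\epsilon(n)$ so that the elements of $S$ are birational and $\lambda(S\cup S^{-1})<1+\epsilon_0$.

We repeat the induction above. Each base is rationally connected and inherits this inequality. So Theorem~\ref{thm:margulis} applies until the base is a point. At each stage, $\Cl(\DD)$ is a quotient of the Picard group of a smooth rationally connected variety. It is therefore finitely generated, and its rank is at most $N$. We may take $b=N$ in Proposition~\ref{prop:lift}. A stage of relative dimension $d$ adds at most $1+2Nd$ to the exponent. Hence $a(n)=n(2N+1)$ works.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rc}]
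Suppose that $S\cup S^{-1}$ has exponent $a$ on $\Bbbk(X)$. Let $u_1,\dots,u_r$ be the affine coordinates of the embedding given by $H$. Each $wu_i$ is a quotient of polynomials of degree $O(|w|^a)$ in fixed rational functions. So its divisor of poles has degree $O(|w|^a)$. The class $f_w^*H$ is dominated by the sum of these divisors. Hence $\deg(w)=O(|w|^a)$, and both theorems follow from Theorem~\ref{thm:size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
Let $a\geq1$ be an exponent for $S\cup S^{-1}$, and put $j=|w|$. Suppose that $f_w$ is defined at $x$. Choose a standard affine chart that contains $f_w(x)$. It suffices to bound the height of $(wu)(x)$ for each coordinate $u$ of this chart. There are finitely many possible $u$, and $wu=P(z)/Q(z)$ with $P$ and $Q$ of size $O(j^a)$.

The denominator may vanish at $x$, so we differentiate. Fix an affine neighborhood $U$ of $x$ with \'etale coordinates, and let $\partial_1,\dots,\partial_n$ be the dual derivations. After changing $z$, we may assume that its entries are regular on $U$ and that $\zz[z]$ is stable under the $\partial_i$. For this, take generators of $\mathcal{O}(U)$ together with finitely many constants.

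The divisor of zeros of $Q(z)$ has degree $O(j^a)$. So its order $\mu$ at $x$ is $O(j^a)$. Choose a multi-index $I$ of length $\mu$ with $(\partial^IQ(z))(x)\neq0$. Since $wu$ is regular at $x$, the Leibniz rule gives
\[
(wu)(x)=\frac{(\partial^IP(z))(x)}{(\partial^IQ(z))(x)}.
\]
Each derivation raises the degree by $O(1)$ and multiplies the coefficient norm by $O(j^a)$. So the numerator and the denominator are integer polynomials of size $O(j^a\log(j+1))$, evaluated at the fixed algebraic point $z(x)$. Their heights are $O(j^{a+1})$.
\end{proof}

\section{Examples and questions}

We end with two examples that separate the case of a group from that of a single map, and with some problems that we leave open.

\begin{example}\label{ex:exterior}
Let $x_1,x_2$ be a basis of $\zz^2$. Multiplication by $1+x_1$ and by $1+x_2$ gives two automorphisms of the exterior algebra $\bigwedge\zz^2\simeq\zz^4$. They define two monomial birational maps of $\pp^4$. The degree of a monomial map is comparable to the norm of its matrix.

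Each element of the group that they generate is the multiplication by some $1+y$ with $y^2=0$. So each element has at most linear degree growth. On the other hand,
\[
(1+x_1)^j(1+x_2)^j=1+jx_1+jx_2+j^2x_1\wedge x_2,
\]
and the group has quadratic degree growth.
\end{example}

\begin{example}\label{ex:free}
Let $S$ consist of the self-maps $(x+1,y)$, $(-1/x,y)$ and $(x,xy)$ of $\pp^1\times\pp^1$, and of their inverses. A word of length $j$ has the form $(g(x),u(x)y)$, with $g\in{\rm PSL}_2(\zz)$ and $\deg u\leq j$. So $D_S(j)$ grows linearly, while the group contains a non-abelian free group. Here the weighted sum of all translates of $H$, with weights $\rho^{|w|}$, diverges for $\rho$ close to $1$. This is why Proposition~\ref{prop:john} maximizes a volume instead of averaging.
\end{example}

Our results give upper bounds only. The first question extends~\cite[Question 9.6]{HP07} to monoids.

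\begin{question}
Assume that $\lambda(S)=1$. Is $D_S(j)$ comparable to $j^a$ for an integer $a$?
\end{question}

A positive answer to the next question would allow the hypothesis of Theorem~\ref{thm:main} to be checked on individual elements.

\begin{question}
Assume that every $f_w$ has first dynamical degree one. Is $\lambda(S)=1$?
\end{question}

Characteristic zero enters through resolution of singularities, the minimal model program, Birkar's theorems and Lemma~\ref{lem:forms}.

\begin{question}
Does Theorem~\ref{thm:main} hold in positive characteristic?
\end{question}

\end{document}
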